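\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\A}{\mathcal A}\newcommand{\B}{\mathcal B}
\newcommand{\la}{\mathfrak a}\newcommand{\lt}{\mathfrak t}
\DeclareMathOperator{\KS}{KS}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\var}{var}\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\im}{im}\DeclareMathOperator{\Lie}{Lie}

\title[Relative Bogomolov conjecture and semistability]
{Relative Bogomolov conjecture and semistability of sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

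\begin{document}
\begin{abstract}
A section of an abelian scheme determines an affine space of linear maps from the tangent space of the base to the Lie algebra. We prove that any counterexample to the relative Bogomolov conjecture over $\Qb$ has a quotient for which this space is semistable. Nothing is assumed about the dimension, the endomorphisms, the monodromy or the reduction. The conjecture follows for simple families with one tangent direction of small Kodaira--Spencer rank, and for simple families of unitary signature $(1,n)$ in all but $2\sqrt n$ dimensions. The semistable case remains open.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Background and main results}
Let $X$ be a variety over $\Qb$, and let $\pi\colon\A\to X$ be an abelian scheme of relative dimension $g$. A symmetric, relatively ample line bundle $L$ gives a N\'eron--Tate height $\widehat h$ on each fibre. A section $P$ of $\pi$ is \emph{generating} if it lies in no proper algebraic subgroup of the geometric generic fibre. It \emph{has dense small points} if the set of $x\in X(\Qb)$ with $\widehat h(P(x))\le\varepsilon$ is Zariski dense for all $\varepsilon>0$.

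The relative Bogomolov conjecture \textbf{(RBC)} of Dimitrov--Gao--Habegger \cite{DGH2} asserts that a generating section with dense small points satisfies $\dim X\ge g$. They state it for subvarieties of abelian schemes, which one recovers from the tautological section. The case of curves goes back to Zhang \cite{ZhICM}.

For a constant family this is the theorem of Ullmo \cite{Ull} and Zhang \cite{Zh}. Its analogue over function fields was completed by Cantat--Gao--Habegger--Xie \cite{CGHX} and Xie--Yuan \cite{XY}. Luo--Yu \cite{LY} extended it to semiabelian varieties, and Hultberg \cite{Hul} and Lin--Lu--Yap \cite{LLY} to globally valued fields. These works concern a single group, in which the points of a subvariety can be added. Values of a section in different fibres cannot be added, and much less is known about them.

K\"uhne \cite{KuRBC} proved \textbf{(RBC)} for fibred products of elliptic schemes. Gao--Habegger \cite{GH} proved the weaker statement for torsion points. Nguyen-Dang \cite{ND} showed how to pass from abelian schemes to their toric extensions. We know of no case in the literature with a simple non-isotrivial generic fibre of dimension at least two.

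Our result is a constraint of linear algebra. Let $\lt$ be the tangent bundle of $X$, let $\la=\Lie(\A/X)$, and write
\[
0\to V\to H\xrightarrow{\ \pr\ }\la\to0
\]
for the Lie algebra of the universal vector extension $\A^\natural$. It carries the Gauss--Manin connection $\nabla$. For $\xi\in\lt$, the Kodaira--Spencer map $\KS(\xi)\colon V\to\la$ sends $w$ to $\pr\nabla_\xi w$. Over an affine open set, lift $P$ to a section $\widetilde P$ of $\A^\natural$. For $w\in V$ put
\[
\theta_w\colon\lt\to\la,\qquad
\theta_w(\xi)=\pr\nabla_\xi\log\widetilde P+\KS(\xi)w .
\]
The logarithmic derivative $\nabla\log\widetilde P$ is algebraic \cite[Appendix]{BP}, and the affine space $\{\theta_w\}$ does not depend on the lift.

\begin{defi}
Let $d=\dim X$, and regard $\lt$, $\la$ and $V$ as vector spaces over an algebraic closure of $\Qb(X)$. The section $P$ is \emph{unstable} if some subspace $U\subset\la$ satisfies
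\[
\dim\theta_w^{-1}(U)>\frac dg\dim U\qquad\text{for all }w\in V.
\]
Otherwise $P$ is \emph{semistable}.
\end{defi}

Let $\var(P)\le\dim X$ be the dimension of the image of $X$ in the moduli space of abelian varieties with a marked point.

\begin{theo}[Semistability]\label{main}
Let $P$ be a generating section with dense small points, and suppose that $\var(P)<g$. After a dominant \'etale base change there exist
\begin{itemize}
\item a quotient $\A/\B$ of relative dimension $g'>0$,
\item a dominant morphism $X\to X'$ along which $(\A/\B,P\bmod\B)$ is pulled back from a pair $(\A',P')$,
\end{itemize}
such that $0<\dim X'=\var(P')<g'$, and $P'$ is semistable and has dense small points.
\end{theo}

\subsection{Applications and limits}
In the next three statements the geometric generic fibre is simple, so the only possible quotient is $\A$ itself.

\begin{coro}\label{cordir}
Suppose that the geometric generic fibre is simple and that $P$ is not torsion. If some vector field $\xi$ satisfies $\KS(\xi)\ne0$ and
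\[
\var(P)\,\bigl(1+\rk\KS(\xi)\bigr)<g,
\]
then $P$ does not have dense small points.
\end{coro}

A single direction is enough, however the family varies in the others.

\begin{coro}\label{corhyp}
Let $(f_s)_{s\in S}$ be any algebraic family of squarefree polynomials of degree $2g$. Let $X$ dominate $\mathbb A^1\times S$, and let $\A$ be the Jacobian of $y^2=(x-t)f_s(x)$. If $2\dim X<g$, no non-torsion section of $\A$ has dense small points.
\end{coro}

Endomorphisms can also force instability.

\begin{coro}\label{corunit}
Suppose that the geometric generic fibre is simple, with multiplication by an imaginary quadratic field of signature $(p,n)$. Let $P$ be a non-torsion section with $d=\var(P)<g$. Then $P$ does not have dense small points in each of the following cases:
\begin{enumerate}
\item[(a)] $(p+1)d<n$;
\item[(b)] $p=1$, and $n-d$ is not of the form $\lfloor n/j\rfloor$ with $j\ge1$.
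\end{enumerate}
\end{coro}

Part (b) concerns families over subvarieties of the $n$-dimensional ball quotients, compact or not. It leaves out at most $2\sqrt n$ of the values $d=1,\dots,n$.

We do not prove \textbf{(RBC)} in full. For example, a section over a curve whose Kodaira--Spencer map is an isomorphism is semistable, and Theorem \ref{main} says nothing about it.

\subsection{Outline of the proof}
Let $\delta_x\colon\lt_x\to\la_x$ be the differential of the Betti map of $P$. We study sections of $aL+b\pi^*P^*L$ that vanish to high order along the graph of $[N]P$, where $N$ is large and $b/N^2$ is small. A short motion in the base moves this graph a long way in the directions $\im\delta_x$. Cauchy's inequality for the leading Taylor coefficient can therefore be applied on an ellipsoid in $\la_x$ that is long along $\im\delta_x$ and thin across it.

If these ellipsoids embed in most fibres, the vanishing conditions are almost independent. We show that they do embed when their volume is a small constant, however elongated they are. Now suppose that an algebraic subbundle $U$ makes $P$ unstable. Then its slices through the ellipsoids have large volume. Ordering the Taylor coefficients by weights that favour $U$, we obtain a nonzero determinant that is too small for the product formula at small points.

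Several ingredients come from earlier work. The description of $\delta_x$ by the Kodaira--Spencer map is that of Andr\'e--Corvaja--Zannier \cite{ACZ}. We use Ax--Schanuel in the manner of Gao \cite{GaoB}, and the submodularity argument of Aka--Breuillard--Rosenzweig--de Saxc\'e \cite{ABRS}. The determinant is an interpolation determinant in the sense of Laurent, arranged as in Bost's slope method \cite{Bost}. The use of semistability follows Faltings--W\"ustholz \cite{FW}.

\subsection{Structure of the article}
Section \ref{sec2} collects known results. Section \ref{sec3} shows that the ellipsoids embed. In Section \ref{sec4} we estimate and count Taylor coefficients. Section \ref{sec5} proves the theorem and its corollaries. Two routine lemmas are proved in Appendix \ref{app}.

\section*{Notation and conventions}
Varieties are integral, and we fix an embedding $\Qb\subset\C$. Line bundles are written additively. We put $dd^c=\frac i\pi\partial\bar\partial$, so that a frame of norm $e^{-\varphi}$ gives curvature $dd^c\varphi$. A place $v$ of a number field $K$ has weight $n_v=[K_v:\Q_v]/[K:\Q]$.

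To \emph{shrink} $X$ is to replace it by a smooth affine variety \'etale over it. Shrinking, changing $L$ and applying an isogeny preserve all the notions of the introduction. We always shrink enough that each abelian subvariety of the geometric generic fibre extends to an abelian subscheme $\B$, whose relative dimension is written $g_\B$. We rigidify $L$ along the zero section and put $M=P^*L$.

\section{Betti maps and heights on abelian schemes}\label{sec2}
\subsection{The Betti map}
On the universal cover of $X(\C)$ the period lattice $H_\Z$ is constant, and $\pr$ identifies $H_\R$ with each $\la_x$. Let $J_x$ be the resulting complex structure on $H_\R$. The \emph{Betti map} $\beta$ is the real-analytic map to $H_\R$ with $\pr\beta=\log P$. Put $\delta_x=\pr\circ\,d\beta_x$.

\begin{lemm}\label{betti}
For each $x\in X(\C)$ there is $w\in V_x$ with $\delta_x=\theta_w$. In particular $\delta_x$ is $\C$-linear.
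\end{lemm}
\begin{proof}
We have $\beta=\log\widetilde P+w$ for a real-analytic section $w$ of $V$. Apply $\pr\circ\nabla$, and note that $\bar\partial w$ takes values in $V$.
\end{proof}

Let $\rk(P)$ be the generic complex rank of $\delta_x$. We need two theorems of Gao. For the second, write the uniformization of the universal abelian variety in Betti coordinates as $\mathbf u\colon H_\R\times\mathfrak H_g\to\mathfrak A_g$.

\begin{theo}[{\cite[Theorem 1.1]{GaoB}}]\label{gao1}
If $P$ is generating, then $\rk(P)$ is the minimum of $\var(P\bmod\B)+g_\B$ over all abelian subschemes $\B$.
\end{theo}

\begin{theo}[Ax--Schanuel, {\cite{GaoAS}, \cite[\S5]{GaoB}}]\label{gao2}
Let $\mathcal F$ be an irreducible germ of complex analytic subset of $H_\R\times\mathfrak H_g$. The smallest bi-algebraic subvariety containing it has the form $Y=(\beta_0+H')\times\mathcal D$, where $H'$ is a rational subspace that is complex at each point of $\mathcal D$. Moreover
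\[
\dim\mathcal F^{\rm Zar}+\dim\mathbf u(\mathcal F)^{\rm Zar}\ge\dim Y+\dim\mathcal F .
\]
\end{theo}

\subsection{Canonical metrics}
Let the data be defined over a number field $K$. At each place, $L$ has a canonical metric for which $[n]^*L\simeq n^2L$ is an isometry. At an infinite place its curvature is the Betti form $\omega$. This form has constant coefficients in Betti coordinates, so $\omega^{g+1}=0$.

We norm $\la_x$ as follows. At an infinite place, $\|\cdot\|$ is the Hermitian norm with $\omega|_{\A_x}=dd^c\|z\|^2$. At a finite place, the unit ball is the Lie algebra of the N\'eron model.

\begin{lemm}\label{bounds}
Let $e_1,\dots,e_g$ be a basis of $\la$. After shrinking $X$ and replacing $L$ by a multiple, there are sections $\mathbf s=(s_0,\dots,s_l)$ of $L$ defining an immersion $\A\to\PP^l$, and functions
\[
\lambda_v(x)=C\log^+|x|_v+c_v\qquad(c_v\ge0,\ c_v=0\text{ for almost all }v),
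\]
such that $\bigl|\log\|\mathbf s(y)\|_v\bigr|\le\lambda_v(x)$ and $\log\|e_j(x)\|_v\le\lambda_v(x)$ for all $x$ and all $y\in\A_x$.
\end{lemm}

Here $|x|_v$ refers to a closed affine embedding of $X$. The norm $\|\mathbf s\|_v$ is the maximum of the canonical norms at a finite place, and their $\ell^2$-norm at an infinite place.

\subsection{Small points}
Suppose that $\rk(P)=d=\dim X$. By \cite[Lemma 5.4.4]{YZ}, the number
\[
D=\int_{X_\sigma(\C)}(P^*\omega)^d
\]
is finite, positive and independent of $\sigma\colon K\to\C$. Put $\mu_\sigma=(P^*\omega)^d/D$. This probability measure is carried by the open set $X_\sigma^\circ$ where $\delta_x$ is injective. We omit $\sigma$ for the fixed embedding.

\begin{theo}[{\cite[Theorem 1.6]{DGH1}, \cite[Theorem 1]{KuEq}, \cite[\S6.2]{YZ}}]\label{equi}
Suppose that $\rk(P)=d$, and let $(x_i)$ be a generic sequence in $X(\Qb)$ with $\widehat h(P(x_i))\to0$. Then the Weil heights of the $x_i$ are bounded. For each $\sigma$, their Galois orbits equidistribute to $\mu_\sigma$.
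\end{theo}

\begin{lemm}\label{dimension}
Suppose that $\rk(P)=d$, and let $\eta>0$. There is $\varepsilon>0$ with the following property. For $m$ large and sufficiently divisible, the sections $f\in H^0(X_\C,mM)$ with $\log\|f\|\le\varepsilon m\lambda+O(1)$ on $X(\C)$ form a space of dimension at most $(1+\eta)Dm^d/d!$.
\end{lemm}

Lemmas \ref{bounds} and \ref{dimension} are proved in Appendix \ref{app}.

\section{Periods in thin ellipsoids}\label{sec3}
In this section and the next we assume that $0<d<g$ and that
\begin{equation}\label{star}
\rk(P\bmod\B)\ge\frac dg\,(g-g_\B)\qquad\text{for every abelian subscheme }\B .
\end{equation}
For $\B=0$ this says that $\rk(P)=d$.

\subsection{Flat subspaces}
For a real subspace $W\subset H_\R$, put
\[
\nu(W)=\min_x\dim_\R(d\beta_x)^{-1}(W),
\]
where $x$ runs over the universal cover. The minimum is attained outside a proper real-analytic subset. Condition \eqref{star} says that $\nu(W)\le\frac dg\dim_\R W$ when $W$ is the real homology of an abelian subscheme.

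\begin{lemm}\label{flat}
Every real subspace $W$ satisfies $\nu(W)\le\frac dg\dim_\R W$.
\end{lemm}
\begin{proof}
Suppose not. We have $\nu(0)=0$ and
\[
\nu(W+W')+\nu(W\cap W')\ge\nu(W)+\nu(W').
\]
So among the nonzero subspaces that maximize $\nu(W)/\dim W$ there is a largest one, $W_0$. It is invariant under monodromy.

By semisimplicity there is an equivariant projector $\varpi$ onto $W_0$. By the theorem of the fixed part, $J_x\varpi J_x^{-1}$ does not depend on $x$; see \cite[\S\S4.1--4.2]{Del} for both facts. Hence $W_1=J_xW_0$ does not depend on $x$. Since $\delta_x$ is $\C$-linear, $\nu(W_1)=\nu(W_0)$, and therefore $W_1=W_0$. So $W_0$ is complex at every point. Write $\dim_\R W_0=2k$ and $\nu(W_0)=2e$, so that $e/k>d/g$.

After shrinking and an isogeny, $P$ gives a map $X\to\mathfrak A_g$. Choose $x$ outside a countable union of proper real-analytic subsets, with two properties. Every abelian subvariety of $\A_x$ is the fibre of an abelian subscheme. The minimum defining $\nu$ is attained at $x$ for $W_0$ and for every rational subspace.

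Near $x$, the fibre $\mathcal F$ of $\beta\bmod W_0$ is a submanifold with complex tangent spaces. It is thus a complex submanifold of dimension $e$. As $\delta_x$ is injective, we may regard it as a germ in $H_\R\times\mathfrak H_g$. Let $Z\subset X_\C$ be its Zariski closure, and let $Y=(\beta(x)+H')\times\mathcal D$ be as in Theorem \ref{gao2}. Then $H'$ is the homology of an abelian subscheme $\B$.

A local branch of $Z$ containing $\mathcal F$ lifts to some component of $\mathbf u^{-1}\mathbf u(Y)$. That component is $Y$, by minimality. So $\beta\bmod H'$ is constant on the branch, and semicontinuity gives
\[
\nu(H')\ge2\dim Z .
\]
Put $W'=W_0\cap H'$ and $\dim_\R W'=2k'$. Since $\beta$ immerses $\mathcal F$ in $\beta(x)+W'$, we have $e\le k'$. The germ $\mathcal F$ lies in the algebraic set
\[
\bigl\{(z,\tau):\tau\in\mathcal D,\ \dim\pr_\tau(W'_\C)\le k',\ z\in\pr_\tau(\beta(x)+W'_\C)\bigr\},
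\]
of dimension at most $\dim\mathcal D+k'$. Theorem \ref{gao2} now gives $\dim Z\ge e+g_\B-k'$. Since $0<e\le k'\le g_\B$,
\[
\frac{\nu(H')}{2g_\B}\ge\frac{e+g_\B-k'}{g_\B}\ge\frac e{k'}\ge\frac ek>\frac dg .
\]
This contradicts \eqref{star}.
\end{proof}

\subsection{Non-divergence}
For $x\in X_\sigma^\circ$, write $z\in\la_x$ as $z'+z''$, with $z'\in\im\delta_x$ and $z''$ orthogonal to $\im\delta_x$. For $r\ge1$ put
\[
q^r_x(z)=r^{-2(g-d)}\|z'\|^2+r^{2d}\|z''\|^2 .
\]
This form has the same determinant as $\|\cdot\|^2$.

\begin{prop}\label{km}
Let $\Omega$ be relatively compact in $X^\circ$, and let $\eta>0$. There is an integer $\kappa\ge1$ such that, for every $r\ge1$,
\[
\mu\bigl\{x\in\Omega:\kappa\,q^r_x(\gamma)\le2\text{ for some nonzero }\gamma\in H_\Z\bigr\}<\eta .
\]
\end{prop}
\begin{proof}
We use the theorem of Kleinbock--Margulis \cite[Theorem 5.2]{KM}. A function $\psi$ is $(C,\alpha)$-good on an open set if, in each ball $B'$ of that set, the locus where $|\psi|<\varepsilon\sup_{B'}|\psi|$ has relative measure at most $C\varepsilon^\alpha$. Consider a continuous family of Euclidean norms on $H_\R$, parametrized by a ball $3^{2g}B$. Suppose that the covolume $\psi_\Gamma$ of each primitive sublattice $\Gamma$ is $(C,\alpha)$-good there, and that $\sup_B\psi_\Gamma\ge c>0$. Then the part of $B$ where some nonzero lattice vector has length less than $\varepsilon$ has measure $O(\varepsilon^\alpha)$. The constant depends only on $C,\alpha,c,g$ and $B$.

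By compactness, it suffices to check these hypotheses for $q^r_x$ on a small ball about each point of $X^\circ$, uniformly in $r$. Let $\Gamma$ have rank $j$, and let $\gamma$ generate $\bigwedge^j\Gamma$. Let $\gamma_i(x)$ be the component of $\gamma$ in $\bigwedge^i_\R\im\delta_x\otimes\bigwedge^{j-i}_\R(\im\delta_x)^\perp$. Then
\[
\psi_\Gamma(x)^2=\sum_i r^{2(dj-gi)}\|\gamma_i(x)\|^2 .
\]
These functions lie in one finite-dimensional space of real-analytic functions. They are therefore uniformly good on a small ball \cite[Proposition 3.4]{KM}, and so are their square roots.

Now let $\gamma$ be any nonzero decomposable real $j$-vector, with span $W$. Its component $\gamma_i(x)$ is nonzero for $i=\dim_\R(W\cap\im\delta_x)$. By Lemma \ref{flat}, this index is at most $dj/g$ for a dense set of $x$. So the continuous function
\[
\gamma\longmapsto\sup_{x\in B}\ \sum_{i\le dj/g}\|\gamma_i(x)\|^2
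\]
is positive on the compact set of decomposable unit vectors. By homogeneity it is bounded below on the nonzero integral ones. Since $r\ge1$, this gives $\sup_B\psi_\Gamma\ge c$.
\end{proof}

\section{Jets along multiples of a section}\label{sec4}
We now assume in addition that $P$ is unstable. After shrinking, $\la$ has a basis $e_1,\dots,e_g$ whose first $u$ vectors span a destabilizing subbundle $U$. So there is an integer $e$ with $ge-du\ge1$ and $\dim\theta_w^{-1}(U)\ge e$ for all $w$. This inequality is the identical vanishing of certain minors, so it holds at every complex point. By Lemma \ref{betti},
\begin{equation}\label{excess}
\dim(U_x\cap\im\delta_x)\ge e\qquad\text{for all }\sigma\text{ and all }x\in X_\sigma^\circ .
\end{equation}

\subsection{The linear system and its filtration}
Fix $\mathbf s$ and $\lambda_v$ as in Lemma \ref{bounds}. Let $\eta>0$ be small in terms of $g$. For each $\sigma$, choose a continuous function $\chi\colon X_\sigma^\circ\to[0,1]$ with compact support and $\int\chi\,d\mu_\sigma>1-\eta$. Put $\Omega_\sigma=\{\chi>0\}$, and take $\kappa$ from Proposition \ref{km}.

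We then choose integers $r,N,n,k$ in this order, each large and sufficiently divisible in terms of everything before it. Constants in $O(\eta)$ depend only on $g$. Constants $C_1,C_2,\dots$ are independent of $r,N,n,k$. Put
\[
a=\kappa r^{2d},\qquad b=\kappa N^2r^{-2(g-d)},\qquad T=kn^2 .
\]
Immerse $\A$ in $(\PP^l)^3$ by $y\mapsto\bigl(y,[n]y,[n]P(\pi y)\bigr)$. The bundle $\mathcal O(1,a,b)$ restricts to
\[
\Lambda=(an^2+1)L+bn^2\pi^*M .
\]
Let $E\subset H^0(\A,k\Lambda)$ be the span of the monomials in the coordinates. Since $n^2\ge1+a+b$, each monomial $f$ satisfies
\begin{equation}\label{mono}
\log\|f\|_v\le T\lambda_v\circ\pi
\end{equation}
for the canonical metric. The pull-back of $k\Lambda$ by $[N]P$ is isometric to $mM$, where $m=T(aN^2+b)+kN^2$.

Give the variable $z_j$ weight $w_j=2$ if $j\le u$, and weight $w_j=3$ otherwise. Order the monomials $z^\alpha$ by weight, and break ties by a monomial order with $z_1\prec\dots\prec z_g$. Every product $z_iz_j$ comes after every variable. This has the following consequence.

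\smallskip\noindent
(I) \emph{Let a power series have least term $cz^\alpha$. Multiply it by a series with constant term $1$, and pass to coordinates $\zeta_j=d_jz_j+\sum_{i>j}c_{ji}z_i+O(z^2)$, with $d_j\ne0$. Then the least term becomes $c\prod_jd_j^{-\alpha_j}\zeta^\alpha$.}
\smallskip

Expand $f\in E$ formally at $[N]P+\exp(\sum z_je_j)$. Let $E_\alpha$ consist of the $f$ whose terms before $z^\alpha$ vanish identically on $X$. The coefficient of $z^\alpha$ is a linear map
\[
c_\alpha\colon E_\alpha\to H^0(X,mM),
\]
which by (I) does not depend on the trivialization. Let $R_\alpha$ be its rank. Let $\Sigma$ be the set of exponents of weight less than $T$, and let $E'$ consist of the $f$ with no term in $\Sigma$. Then
\[
R:=\dim E/E'=\sum_{\alpha\in\Sigma}R_\alpha .
\]

\subsection{The local model}
Cover each $\overline{\Omega_\sigma}$ by finitely many charts. For $x\in\overline{\Omega_\sigma}$, define on a large ball of $\C^d\times\C^g$ the map
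\[
\Phi_x(s,z)=[N]P(t)+\exp\Bigl(\sum z_je_j(t)\Bigr),\qquad t=x+s/N .
\]
Identify $z$ with $\sum z_je_j(x)\in\la_x$, and put
\[
Q_x(s,z)=a\|z+\delta_xs\|^2+bN^{-2}\|\delta_xs\|^2 .
\]
This positive definite form does not depend on $N$.

\begin{lemm}\label{model}
Fix $r$, a ball in $\C^d\times\C^g$ and $\varepsilon>0$. For $N$ and $n$ large, and for all $k$ and all $x\in\overline{\Omega_\sigma}$, the bundle $\Phi_x^*(k\Lambda)$ has a holomorphic frame $\mathbf e$ on this ball with
$\bigl|\log\|\mathbf e\|+TQ_x\bigr|\le\varepsilon T$.
\end{lemm}
\begin{proof}
The Betti coordinates of $\Phi_x(s,z)$ are $N\beta(t)+\pr_t^{-1}\bigl(\sum z_je_j(t)\bigr)$. As $N\to\infty$, their differential tends to $\pr_x^{-1}(\delta_x\,ds+dz)$. The convergence is in $C^\infty$ on balls, and it is uniform in $x$. Hence
\[
\Phi_x^*\omega\to dd^c\|z+\delta_xs\|^2,\qquad
N^2\Phi_x^*\pi^*P^*\omega\to dd^c\|\delta_xs\|^2 .
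\]
So $n^{-2}c_1(\Phi_x^*\Lambda)-dd^cQ_x$ tends to $0$ as $N,n\to\infty$. By the $dd^c$-lemma on a slightly larger ball, this form has a potential bounded by $\varepsilon$. Thus the weight of a frame of $\Phi_x^*\Lambda$ is within $\varepsilon n^2$ of the sum of $n^2Q_x$ and a pluriharmonic function. Absorb that function into the frame, and take the $k$-th power.
\end{proof}

Let $s(z)$ minimize $Q_x(\cdot,z)$. It is linear in $z$, and
\[
Q_x(s,z)=q_x(z)+Q_x(s-s(z),0),\qquad
q_x(z)=\frac{ab}{aN^2+b}\|z'\|^2+a\|z''\|^2 .
\]
Note that $\frac\kappa2q^r_x\le q_x\le\kappa q^r_x$. Let $d_j(x)$ be the $q_x$-distance from $e_j$ to the span of $e_1,\dots,e_{j-1}$. The Gram--Schmidt process gives linear coordinates $\zeta_j=d_j(x)z_j+\sum_{i>j}c_{ji}z_i$ with $q_x=\sum|\zeta_j|^2$. On $\Omega_\sigma$ we have
\begin{equation}\label{covol}
|\log d_j|\le g\log r+C_1,\qquad
\sum_{j\le g}\log d_j\le C_1,\qquad
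\sum_{j\le u}\log d_j\le-\log r+C_1 .
\end{equation}
The first two bounds follow from the shape of $q^r_x$. For the third, note that $d_1\cdots d_u$ is the $q_x$-norm of $e_1\wedge\dots\wedge e_u$. By \eqref{excess}, $U_x$ has a $\|\cdot\|$-orthonormal basis with $e$ vectors in $\im\delta_x$. Hadamard's inequality then bounds this norm by a constant times $r^{-(g-d)e+d(u-e)}=r^{du-ge}$.

\subsection{Cauchy estimates}
\begin{prop}\label{cauchy}
Let $\alpha\in\Sigma$, let $x$ be a point of $X$ over a number field, and let $v$ be a place of that field. The map $f\mapsto c_\alpha(f)(x)$ on $E_\alpha$ has a linear extension $\ell$ to $E$, with values over the completion at $v$, such that for every monomial $f$:
\begin{enumerate}
\item[(a)] $\log\|\ell(f)\|_v\le2T\lambda_v(x)$ if $v$ is finite;
\item[(b)] $\log\|\ell(f)\|_v\le2T\lambda_v(x)+2gT+T\log a$ if $v$ is infinite.
\end{enumerate}
If $v$ is infinite and $x\in\Omega_\sigma$, there is also an extension such that
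\begin{enumerate}
\item[(c)] $\log\|\ell(f)\|_v\le C_2T+\sum_j\alpha_j\log d_j(x)$.
\end{enumerate}
At infinite places the values are taken over $\C$, and $x$ may be any complex point.
\end{prop}
\begin{proof}
Put $y=[N]P(x)$. In each case $\ell(f)$ will be the coefficient of $\zeta^\alpha$ in a suitable expansion, rescaled as in (I). It then agrees with $c_\alpha(f)(x)$ on $E_\alpha$.

(a) From the N\'eron model of $\A_x$ at $v$, remove the components of the special fibre that miss $y$. Extend $L$ to the resulting smooth scheme. By N\'eron's theorem \cite[Chapter 11, Theorem 5.1]{Lang}, the canonical metric on its unramified integral points is a constant multiple of the model metric. These points are dense in the special fibre. So the Taylor coefficients of $f$ at $y$, in integral coordinates and an integral frame, have norm at most $\sup_{\A_x}\|f\|_v$.

Take coordinates dual to a basis of the N\'eron lattice that is adapted to the flag of the $e_j$. The factors $d_j$ in (I) then satisfy $|d_j|_v\le\|e_j\|_v$. Conclude by Lemma \ref{bounds}, \eqref{mono} and $|\alpha|\le T$.

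(b) Along $z\mapsto y+\exp z$, the bundle $k\Lambda$ has a frame with weight $k(an^2+1)\|z\|^2\le2aT\|z\|^2$. Take $\|\cdot\|$-orthonormal coordinates adapted to the flag, and apply Cauchy's inequality on the polydisc of radius $a^{-1/2}$. Conclude as in (a).

(c) Apply Lemma \ref{model} with $\varepsilon=1$, and write $\Phi_x^*f=F\mathbf e$. Let $\ell(f)$ be $\mathbf e(0)\prod_jd_j(x)^{\alpha_j}$ times the coefficient of $\zeta^\alpha$ in $F(s(z),z)$.

If $f\in E_\alpha$, the terms of $F(s,z)$ before $z^\alpha$ vanish for all $s$. Substituting $s=s(z)$ then leaves the coefficient of $z^\alpha$ equal to its value at $s=0$. So $\ell$ is an extension.

On the polydisc $|\zeta_j|\le1$ we have $Q_x(s(z),z)\le g$. For $N$ large, the points $x+s(z)/N$ stay in a fixed compact neighbourhood of $\overline{\Omega_\sigma}$, where $\lambda_v$ is bounded. The estimate follows from \eqref{mono} and Cauchy's inequality.
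\end{proof}

\subsection{Independence of the conditions}
\begin{prop}\label{rank}
For each $j$,
\[
\bar\alpha_j:=\frac1{RT}\sum_{\alpha\in\Sigma}R_\alpha\alpha_j=\frac1{(g+1)w_j}+O(\eta).
\]
\end{prop}
\begin{proof}
Put $R_0=Dm^d/d!$. We show that
\[
R_\alpha\le(1+\eta)R_0\quad(\alpha\in\Sigma),\qquad R\ge(1-O(\eta))R_0\,\#\Sigma .
\]
The weights $R_\alpha/R$ are then within $O(\eta)$ of the uniform distribution on $\Sigma$ in total variation. The claim follows by computing the centroid of the simplex $\sum w_j\alpha_j\le T$.

Proposition \ref{cauchy}(b) gives $\log\|c_\alpha(f)\|\le2T\lambda+O(1)$ on $X(\C)$, for each $f\in E_\alpha$. Since $T/m\le N^{-2}$, Lemma \ref{dimension} gives the first bound.

For the second we work at the fixed embedding. Let $\Omega'\subset\Omega$ be the open set where $q_x(\gamma)>1$ for all nonzero periods $\gamma$. By Proposition \ref{km}, $\mu(\Omega')>1-2\eta$. For $x\in\Omega'$, the ellipsoid
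\[
\mathcal E_x=\Bigl\{z\in\la_x:\sum_j2w_j|\zeta_j|^2<1-\eta\Bigr\}
\]
lies in $\{q_x<1/4\}$, so $\exp$ is injective on it. Let $\mathcal U\subset\A(\C)$ be the open tube formed by the sets $[N]P(x)+\exp\mathcal E_x$, for $x\in\Omega'$.

\emph{Step 1: elements of $E'_\C$ are small on $\mathcal U$.}
Choose $\rho>1$ with $\rho^6(1-\eta)\le1-\eta/2$. Given $z\in\mathcal E_x$, let $z_\vartheta$ be the vector with coordinates $\vartheta^{w_j}\zeta_j$. Consider the disc
\[
\vartheta\longmapsto\bigl(s(z_\vartheta)-s(z),\,z_\vartheta\bigr),\qquad|\vartheta|\le\rho .
\]
It passes through $(0,z)$ at $\vartheta=1$. Along it, $Q_x$ equals $q_x(z_\vartheta)$ plus a constant. For $|\vartheta|=\rho$,
\[
q_x(z_\vartheta)-q_x(z)=\sum_j(\rho^{2w_j}-1)|\zeta_j|^2\le(1-\eta/2)\log\rho .
\]
An element $f\in E'_\C$ vanishes on this disc to order at least $T$ at $\vartheta=0$. By the Schwarz lemma and Lemma \ref{model}, the norm of $f$ at $\Phi_x(0,z)$ is at most $\exp\bigl(2\varepsilon T-\frac\eta2T\log\rho\bigr)$ times its supremum on the disc.

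On the region in question, the logarithms of the canonical and Fubini--Study norms differ by at most $k(1+a+b)\sup\lambda$. This is at most $\varepsilon T$ for $n$ large. Taking $\varepsilon$ small, we find $c>0$, independent of $k$, such that
\begin{equation}\label{small}
\sup_{\mathcal U}\|f\|_{\rm FS}\le e^{-cT}\sup_{\A(\C)}\|f\|_{\rm FS}\qquad(f\in E'_\C).
\end{equation}

\emph{Step 2: the Bergman function.}
Let $\overline\A$ be a resolution of the closure of $\A$ in $(\PP^l)^3$, with a smooth volume form $dV$. Let $\psi$ be the Fubini--Study curvature of $\Lambda$, a smooth semipositive form on $\overline\A$. Put $h=g+d$. Then $\dim E\sim k^h\int\psi^h/h!$.

Let $B_k$ be the Bergman function of $H^0(\overline\A,k\Lambda)$. By the local Morse inequality \cite[Theorem 1.1]{Ber}, $k^{-h}B_k$ is uniformly bounded and $\limsup k^{-h}B_k\,dV\le\psi^h/h!$ at each point.

The Bergman function of $E'_\C$ has integral $\dim E'$ and is at most $B_k$. By \eqref{small} it tends to $0$ uniformly on $\mathcal U$. Fatou's lemma on the complement of $\mathcal U$ gives
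\[
\liminf_{k\to\infty}k^{-h}R\ge\int_{\mathcal U}\psi^h/h! .
\]

\emph{Step 3: the mass of the tube.}
The tube does not depend on $n$. As $n\to\infty$, Lemma \ref{bounds} shows that local potentials of $n^{-2}\psi$ converge locally uniformly on $\A(\C)$ to those of $a\omega+b\pi^*P^*\omega$. The top powers then converge weakly \cite{BT}. Since $\mathcal U$ is open and $\omega^{g+1}=0$, we obtain for $n$ and then $k$ large
\[
\frac R{T^h}\ge(1-\eta)\int_{\Omega'}\frac{(bP^*\omega)^d}{d!}\int_{\mathcal E_x}\frac{(a\omega)^g}{g!} .
\]
The determinant of $q_x$ relative to $\|\cdot\|^2$ is $a^gb^d/(aN^2+b)^d$. The mass of $\mathcal E_x$ for $(dd^cq_x)^g/g!$ is $(1-\eta)^g/(g!\prod w_j)$. So the right-hand side equals
\[
\frac{(1-\eta)^{g+1}}{g!\prod_jw_j}\cdot\frac{(aN^2+b)^d}{d!}\,D\,\mu(\Omega').
\]
Finally $\#\Sigma\sim T^g/(g!\prod w_j)$, and $m/T\to aN^2+b$ as $n\to\infty$. This proves the second bound.
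\end{proof}

\section{Proof of the main results}\label{sec5}
\subsection{The determinant}
\begin{theo}\label{core}
Suppose that $0<d<g$ and that \eqref{star} holds. If $P$ has dense small points, then $P$ is semistable.
\end{theo}
\begin{proof}
Suppose that $P$ is unstable, and use the notation of Section \ref{sec4}. There is a generic sequence of points along which $\widehat h\circ P$ tends to $0$. Every tail of it is Zariski dense. So for each $\alpha\in\Sigma$ we can choose $R_\alpha$ points $x_{\alpha,i}$, as far along the sequence as we wish, at which evaluation is bijective on $c_\alpha(E_\alpha)\otimes\Qb$.

Choose monomials $f_1,\dots,f_R$ forming a basis of $E/E'$. Extend each map $f\mapsto c_\alpha(f)(x_{\alpha,i})$ from $E_\alpha$ to a linear map $\ell_{\alpha,i}$ on $E$. These maps vanish on $E'$. Put
\[
\Delta=\det\bigl(\ell_{\alpha,i}(f_j)\bigr)\in\bigotimes_{\alpha,i}(mM)_{x_{\alpha,i}} .
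\]
In a basis of $E/E'$ adapted to the filtration, the matrix is block triangular. Its diagonal blocks are invertible and do not depend on the extensions. Hence $\Delta\ne0$, and $\Delta$ does not depend on the extensions. In particular we may compute it with different extensions at different places.

Work over a number field containing all the $x_{\alpha,i}$. If these points are far enough along the sequence, the product formula gives
\[
\sum_vn_v\log\|\Delta\|_v=-m\sum_{\alpha,i}\widehat h(P(x_{\alpha,i}))\ge-RT .
\]
We bound the left-hand side by Proposition \ref{cauchy}. At an infinite place, use for each row the better of (b) and (c). The logarithms of its entries are then at most
\[
2T\lambda_v(x)+(C_2+2g)T+\chi(x)\sum_j\alpha_j\log d_j(x)+(1-\chi(x))\,T\log a ,
\]
where $x=x_{\alpha,i}$.

Let $I_j$ be the average over $\sigma$ of $\int\chi\log d_j\,d\mu_\sigma$. By Theorem \ref{equi}, the sums $\sum_vn_v\lambda_v(x)$ are bounded along the sequence. Moreover the averages of $\chi$ and $\chi\log d_j$ over the conjugates of $x$ converge to the corresponding integrals. Expanding the determinant and dividing by $RT$, we get
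\[
-1\le\frac{\log R}T+C_3+\sum_j\bar\alpha_jI_j+\eta\log a .
\]
The term $(\log R)/T$ tends to $0$ with $k$, and $\log a=\log\kappa+2d\log r$. By Proposition \ref{rank} and \eqref{covol},
\begin{align*}
\sum_j\bar\alpha_jI_j
&\le\frac1{g+1}\Bigl(\frac13\sum_{j\le g}I_j+\frac16\sum_{j\le u}I_j\Bigr)+O(\eta)\log r+C_4\\
&\le\Bigl(O(\eta)-\frac1{6(g+1)}\Bigr)\log r+C_5 .
\end{align*}
Therefore $\bigl(\frac1{6(g+1)}-O(\eta)\bigr)\log r\le C_6$. This is false when $\eta$ is small and $r$ is large.
\end{proof}

\subsection{Passing to a quotient}
\begin{proof}[Proof of Theorem \ref{main}]
Choose $\B\ne\A$ to minimize $\var(P\bmod\B)/(g-g_\B)$. Write $d'$ and $g'$ for the numerator and the denominator. Comparison with $\B=0$ gives $d'<g'$.

After shrinking, the pair $(\A/\B,P\bmod\B)$ descends to a pair $(\A',P')$ over a variety $X'$ of dimension $d'$. The section $P'$ is generating and has dense small points. If $d'=0$, it would be a single point of height $0$, hence torsion. So $d'>0$.

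Let $\mathcal C\subset\A'$ be an abelian subscheme. Theorem \ref{gao1} and the minimality of $d'/g'$ give
\[
\rk(P'\bmod\mathcal C)\ge\min_{\mathcal C'\supset\mathcal C}
\Bigl(\frac{d'}{g'}(g'-g_{\mathcal C'})+g_{\mathcal C'}-g_{\mathcal C}\Bigr)
\ge\frac{d'}{g'}(g'-g_{\mathcal C}).
\]
So $P'$ satisfies \eqref{star}, and Theorem \ref{core} applies.
\end{proof}

\subsection{The corollaries}
In each corollary, suppose that $P$ has dense small points. On a simple abelian variety a non-torsion point is generating. By Theorem \ref{main}, we may replace $X$ by $X'$ and assume that $P$ is semistable, with $0<d=\dim X=\var(P)<g$.

\begin{proof}[Proof of Corollary \ref{cordir}]
Since $\KS(\xi)\ne0$, the vector $\xi$ has nonzero image in the tangent space of $X'$. By the Nullstellensatz there is a nonzero tangent vector over an algebraic closure of $\Qb(X')$ whose Kodaira--Spencer rank is no larger. Call it $\xi$ again. Let $U$ be spanned by $\theta_0(\xi)$ and $\im\KS(\xi)$. Then $\xi\in\theta_w^{-1}(U)$ for all $w$, while $d\dim U<g$. This contradicts semistability.
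\end{proof}

\begin{proof}[Proof of Corollary \ref{corhyp}]
The monodromy in $t$ is Zariski dense in $\mathrm{Sp}_{2g}$ \cite[Theorem 10.1.16]{KS}, so the geometric generic fibre is simple. For $0\le i<g$,
\[
\nabla_{\partial_t}\frac{x^i\,dx}y=\frac{x^i\,dx}{2(x-t)y}\equiv t^i\,\frac{dx}{2(x-t)y}
\]
modulo holomorphic forms. The class of $dx/((x-t)y)$ is not holomorphic, because no function on the curve has a single simple pole. So $\KS(\partial_t)$ has rank one. Lift $\partial_t$ to an open subset of $X$ and apply Corollary \ref{cordir}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corunit}]
The quadratic field splits $H$ into two horizontal summands $H_\pm$ of rank $g=p+n$. Label them so that $\dim\la_-=n$ and $\dim V_-=p$. The $\la_-$-component of $\theta_w$ depends only on the $V_-$-component of $w$.

(a) The images of all these components lie in a subspace $U_-\subset\la_-$ of dimension at most $(p+1)d<n$. So $U=\la_+\oplus U_-$ is a proper subspace with $\theta_w^{-1}(U)=\lt$. This contradicts semistability.

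(b) Now the components form a pencil $\phi_0+w\phi_1\colon\lt\to\la_-$, with $w$ a scalar. By assumption there is $j\ge1$ with $\lfloor n/(j+1)\rfloor<n-d<\lfloor n/j\rfloor$. Since $g=n+1$, this gives
\[
jn>(j+1)d,\qquad j(g-d)<g .
\]
By the first inequality, there are linear forms $\ell_0,\dots,\ell_{j-1}$ on $\la_-$, not all zero, such that
\[
\Bigl(\sum_iw^i\ell_i\Bigr)\circ(\phi_0+w\phi_1)=0
\]
identically in $w$. Put $U=\la_+\oplus\bigcap_i\ker\ell_i$, of codimension $c$ with $1\le c\le j$.

For general $w$, the map $\lt\to\la/U$ induced by $\theta_w$ is killed by a nonzero linear form. So it has rank at most $c-1$, and the same then holds for all $w$. Since $c(g-d)<g$,
\[
\dim\theta_w^{-1}(U)\ge d-c+1>\frac dg\,(g-c).
\]
This contradicts semistability.
\end{proof}

\appendix
\section{Estimates near the boundary}\label{app}
\begin{proof}[Proof of Lemma \ref{bounds}]
By Gabber's lemma \cite{Gab}, after shrinking, $\A$ extends to a semiabelian scheme $\mathcal G$ over a projective $\mathcal O_K$-model of $X$. At an algebraic point $x$, the pull-back of $\mathcal G$ is the identity component of the N\'eron model. Each $e_j$ is a rational section of the vector bundle $\Lie\mathcal G$ that is regular on the affine variety $X$. This gives the bound on $\|e_j\|_v$ at the finite places.

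As $X$ is affine, a multiple of $L$ has sections $\mathbf s$ defining an immersion. A global section $f$ of $iL$ is integral over $K[X][\mathbf s]$. Hence
\[
\log\|f\|_v\le i\log\|\mathbf s\|_v+\lambda_v\circ\pi
\]
for suitable $C$ and $c_v$. The same holds with the roles of $\mathbf s$ and $[2]^*\mathbf s$ exchanged. So $\gamma_v=\log\|\mathbf s\|_v$ satisfies $|\gamma_v\circ[2]-4\gamma_v|\le\lambda_v\circ\pi$. Since $\gamma_v$ is bounded on each fibre, it follows that $|\gamma_v|\le\lambda_v\circ\pi$.

At an infinite place, $\omega$ and the Fubini--Study form are cohomologous on each fibre. So $\|e_j\|^2$ is a constant times the Haar average of the squared Fubini--Study length of the invariant vector field $e_j$. That length is the norm of the family $s_i\,e_j(s_{i'})-s_{i'}\,e_j(s_i)$ of global sections of $2L$, divided by $\|\mathbf s\|^2$. The displayed inequality bounds it.
\end{proof}

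\begin{proof}[Proof of Lemma \ref{dimension}]
We may take $C$ to be an integer. Let $i$ be a power of $2$. Let $X_i$ be the normalized closure of $X$ in a product of two projective spaces, under $x\mapsto(x,[i]P(x))$. Write $G$ and $i^2M_i$ for the two pull-backs of $\mathcal O(1)$.

The $M_i$ converge to the geometric part of the canonical adelic extension of $M$. So the numbers $M_i^jG^{d-j}$ converge, and $M_i^d\to D$; see \cite[\S4.1, Lemma 5.4.4 and \S6.1]{YZ}. Fix $i$ with
\[
(M_i+2Ci^{-2}G)^d<(1+\eta)D,
\]
and put $\varepsilon=i^{-2}$.

Let $m$ be divisible by $i^2$, and let $f$ be as in the statement. By Lemma \ref{bounds}, $f$ is a rational section of $m(M_i+2Ci^{-2}G)$ with bounded Fubini--Study norm. It is therefore regular on the normal variety $X_i$. This bundle is nef, so asymptotic Riemann--Roch gives the bound.
\end{proof}

\end{document}
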